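\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\def\O{\mathcal O}
\def\A{\mathbb A}
\def\bH{\mathbf H}
\def\m{\mathfrak m}
\def\gen#1{\langle #1\rangle}
\DeclareMathOperator\cl{cl}
\DeclareMathOperator\Spa{Spa}
\DeclareMathOperator\Hom{Hom}

\begin{document}
\title{Simple compact groups in perfectoid geometry\\ and the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the almost simple group objects in proper v-sheaves over an algebraically closed perfectoid field of characteristic $p\geq5$. After an extension of the base field, each of them is a central quotient of a Chevalley group over the ring of integers of an untilt, or over a quotient of that ring. No Lie algebra, linear representation or untilt is given in advance: the coefficient ring is recovered from the group law, as a quotient of Fontaine's ring $A_{\mathrm{inf}}$. The proof rests on a theory of generic points and reductions which applies to all proper group v-sheaves.
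\end{abstract}

\section*{Introduction}

The proof by Colmez and Fontaine~\cite{CF} that weakly admissible filtered modules are admissible brought a new kind of analytic group into $p$-adic Hodge theory. The spaces $(B^+_{\mathrm{cris}})^{\varphi^h=p^d}$ are in general neither $p$-adic Lie groups nor rigid analytic groups, and yet they have a dimension. Colmez~\cite{Col}, and then Plût~\cite{Plut} with his spectral groups, constructed categories in which this makes sense. Le Bras~\cite{LB} classified the resulting $\mathbb Q_p$-vector spaces by coherent sheaves on the Fargues--Fontaine curve~\cite{FF}.

All these objects now live among the v-sheaves~\cite{Sch} over an algebraically closed perfectoid field $F$ of characteristic $p$. We take $F$ spherically complete, with value group $\mathbb R_{>0}$, and call \emph{compact group} a group v-sheaf which is proper over $F$. Profinite groups are examples. So are, after canonical compactification, the lattices of Banach--Colmez spaces and the affinoid groups over any untilt $F^\sharp$ of $F$. Closed subgroups and quotients give many more.

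The commutative compact groups are very flexible. By the fundamental exact sequence, the additive groups of all the untilts of characteristic zero are quotients of a single group, and each of their lattices can be divided further by any profinite subgroup. For non-commutative groups Lie's method is not available, since a v-sheaf has no tangent space and may have no non-constant functions.

\bigbreak

We prove here that the simple compact groups nevertheless obey a Cartan--Killing classification, whose continuous parameter is supplied by the Fargues--Fontaine curve. The first step is a general structure theorem.

\begin{mainthm}\label{A}
Every compact group $G$ has a closed normal subgroup $G^0$ such that:
\begin{enumerate}
\item $G/G^0$ is an ordinary compact topological group, and $G^0$ has a unique translation invariant Berkovich point $\eta$;
\item the residue field $k(\eta)$ is the union of the perfect function fields of the algebraic groups onto which $G^0$ reduces;
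\item every point $x$ of $G^0$ killed by all these reductions satisfies $x^{p^n}\to1$.
\end{enumerate}
\end{mainthm}

The \emph{dimension} of $G$ is the transcendence degree of $k(\eta)$ over the residue field $k$ of $F$. As for compact Lie groups, we say that $G$ is \emph{almost simple} if $0<\dim G<\infty$ and every non-trivial quotient of $G$ by a closed normal subgroup is non-commutative of dimension $\dim G$. Write $\O^\sharp$ for the closed unit disc of an untilt $F^\sharp$, regarded as a compact ring. It is a quotient of the sheaf $\A$ given by Fontaine's ring $A_{\mathrm{inf}}$. We allow $F^\sharp=F$.

\begin{mainthm}\label{B}
Let $p\geq5$, and let $G$ be an almost simple compact group. After an extension of $F$, there is an isomorphism
\[ G\simeq \bH(\O^\sharp/a)/A, \]
where $\bH$ is a simply connected almost simple Chevalley group scheme, $F^\sharp$ is an untilt, $a\in F^\sharp$ satisfies $|a|<1$, and $A$ is a closed central subgroup. Conversely, all these groups are almost simple. The group $G$ determines $\bH$, and it determines the kernel of $\A\to\O^\sharp/a$ up to a power of Frobenius.
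\end{mainthm}

\begin{maincor}
If moreover $G$ has no commutative closed normal subgroup of positive dimension over any extension of $F$, then $a=0$. Thus $G$ becomes, over an extension of $F$, the compactified diamond of a rigid analytic group. The untilt in Theorem~\ref{B} is then either the base field itself or the one attached to a unique closed point of its Fargues--Fontaine curve.
\end{maincor}

When $a\neq0$, the kernel of $\A\to\O^\sharp/a$ depends only on the closed disc of radius $|a|$ around $F^\sharp$ in the space of untilts. The remaining almost simple groups therefore correspond to non-classical points. We do not treat $p=2,3$, where Chevalley groups have additional normal subgroups, nor non-compact groups.

\bigbreak

The closest earlier work belongs to model theory. Hrushovski and Rideau~\cite{HR} study the stably dominated groups definable in an algebraically closed valued field. They describe those contained in an affine algebraic group by group schemes over the valuation ring, and show that the only infinite definable fields are the valued field and its residue field. In particular no new untilt occurs in their setting. Untilts do become interpretable in continuous logic, by a theorem of Rideau-Kikuchi, Scanlon and Simon~\cite{RSS}.

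Parts (1) and (2) of Theorem~\ref{A} adapt to v-sheaves a known circle of ideas: Berkovich's product of points~\cite[\S5.2]{Ber}, the stability of metric valued fields and the generic types of their groups~\cite{BY1,BY2}, idempotent types~\cite{New,CGK}, and stable domination and coding by lattices~\cite{HHM,HR}. We give direct proofs. In the proof of Theorem~\ref{B}, the ring structure on a root subgroup is obtained as in Zilber's field theorem~\cite[Ch.~3]{Poi}, and the last step follows the proof of the isomorphism theorem for reductive groups by Takeuchi and Steinberg~\cite{St}.

\bigbreak

Theorem~\ref{A} is proved in the first section. The second section derives Theorem~\ref{B} from two facts:
\begin{itemize}
\item the torus, the root subgroups and the big cell of the reduction of $G$ lift to $G$;
\item each root subgroup is a ring $\O^\sharp/a$, and this ring is the same for all roots.
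\end{itemize}

\subsection*{Notations}

A non-archimedean field is \emph{maximal} if it is algebraically closed and spherically complete, with value group $\mathbb R_{>0}$. Every non-archimedean field embeds in a maximal one. Finite-dimensional normed spaces over a maximal field have orthonormal bases.

The field $F$ is maximal of characteristic $p$, and we fix a ring section $k\to\O_F$. An \emph{extension} is a maximal valued field $C\supset F$, with ring of integers $\O_C$, maximal ideal $\m_C$ and residue field $k_C$. Embeddings are isometric and $F$-linear. The letter $\varpi$ denotes a non-zero element of $\m_F$; to \emph{enlarge} $\varpi$ is to bring $|\varpi|$ closer to~$1$.

We write $\O$ for the sheaf $(A,A^+)\mapsto A^\circ$, and $\A=W(\O)$, with Frobenius $\varphi$ and Teichmüller map $[\cdot]$. An element $\xi=\sum[\xi_i]p^i$ of $W(\O_F)$ with $|\xi_0|<1=|\xi_1|$ defines an untilt, and $\O^\sharp=\A/\xi$ has as $C$-points the valuation ring of $C^\sharp$ \cite[\S6.2]{SW}.

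Algebraic groups over $k$ are reduced and are considered up to perfection. Thus $k(H)$ is the perfect closure of the function field of $H$.

\section{Compact groups}

\subsection{Compact spaces}

\begin{df}
A \emph{compact space} is a v-sheaf which is proper over $\Spa(F,\O_F)$.
\end{df}

For a perfectoid $F$-algebra $A$, let $M(A)$ be the sheaf $(A',A'^+)\mapsto\Hom_F(A,A')$. We use the formal properties of proper maps~\cite[\S\S12, 18]{Sch} in the following form.
\begin{itemize}
\item The compact spaces are the quotients of the spaces $M(A)$ by closed equivalence relations. They are stable under fibre products and countable products.
\item A \emph{point} of $V$ is an element of some $V(C)=V(C,\O_C)$. Two points have the same \emph{class} if they become equal in a common extension. The classes $\cl(x)$ form a compact Hausdorff space $B(V)$. For $V=M(A)$ it is the Berkovich spectrum of $A$, and in general it is a quotient of such a spectrum.
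\item The closed subspaces of $V$ correspond to the closed subsets of $B(V)$. Images of morphisms are closed. For a decreasing directed family of closed subspaces, the image of the intersection is the intersection of the images. We refer to this last property as \emph{compactness}.
\item A closed subspace of $V\times V'$ which is a graph on points is the graph of a morphism.
\item A point $x\in V(C)$ is \emph{rational}, that is, lies in $V(F)$, if and only if $ix=jx$ for all pairs of embeddings $i,j:C\to C'$.
\end{itemize}
Here and below, a statement that a point exists allows the field $C$ to be enlarged. Convergence of points means convergence of their classes. If all the points of $V$ are rational, then $V$ is the sheaf attached to the topological space $B(V)$, and we call it \emph{constant}.

\subsection{Independence}

The tensor product norm of two complete valued extensions of a complete algebraically closed field is multiplicative~\cite[Cor.~3.14]{Poin}. Two extensions $C_1,C_2\subset C$ are \emph{independent} if $C$ induces this norm on $C_1\otimes_FC_2$. Representing two classes $\omega,\omega'$ over independent fields gives a class $\omega\otimes\omega'\in B(V\times V')$. This operation is well defined, associative, symmetric and functorial.

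Two points $x,y$ are \emph{independent} if $\cl(x,y)=\cl(x)\otimes\cl(y)$. A point is independent of $C$ if it is independent of $\mathrm{id}\in M(C)(C)$. The points of class $\omega$ which are independent of $C$ form a single class $\omega_C\in B(V_C)$.

\begin{lem}\label{limit}
The product $\otimes$ is separately continuous. Consequently, let $x_i\in V(C)$ and $y_n\in V'(C)$. If $(x_i,y_n)$ has class $\omega$ for all $i<n$ and class $\omega'$ for all $i>n$, then $\omega=\omega'$.
\end{lem}

\begin{proof}
For the first assertion we may take $V=M(A)$ and $V'=M(A')$. Fix $\sigma'\in B(V')$. Up to terms killed by $\sigma'$, an element of $A\otimes A'$ is $\sum a_i\otimes b_i$ with the $b_i$ orthonormal for $\sigma'$. Its absolute value at $\sigma\otimes\sigma'$ is $\max|a_i|_\sigma$, which is continuous in $\sigma$.

For the second, take $C$ as base field. The points are then rational, hence independent. If $\sigma,\sigma'$ are cluster classes of the two sequences, the two iterated limits show that $\sigma\otimes\sigma'$ lies above both $\omega$ and $\omega'$.
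\end{proof}

\begin{lem}\label{rational}
A point which is independent of itself is rational. A non-rational class contains arbitrarily many distinct points over a suitable extension.
\end{lem}

\begin{proof}
Suppose that independent points of the class of $x$ are equal. For $i,j:C\to C'$, both $ix$ and $jx$ are equal to a point of this class independent of $C'$, so $x$ is rational. Otherwise, any family of independent points of this class consists of distinct points.
\end{proof}

Let $C_0,C$ be extensions. A point of $M(C_0)_C$ is an embedding $j:C_0\to C'$ with $C'\supset C$. A non-empty closed subspace $Y\subset M(C_0)_C$ defines a supremum seminorm $\|\cdot\|_Y$ on $C\otimes_FC_0$, and the supremum is attained.

\begin{lem}\label{sup}
The formation of $\|\cdot\|_Y$ commutes with extension of $C$. If $\|\cdot\|_Y=\|\cdot\|_{Y'}$, then $Y$ meets $Y'$.
\end{lem}

\begin{proof}
Write $g\in C'\otimes C_0$ as $\sum b_mg_m$, with $b_m\in C'$ orthonormal over $C$ and $g_m\in C\otimes C_0$. Its supremum is at most $\max\|g_m\|_Y$. This value is attained at a point of $Y$ which is independent of $C'$ over $C$.

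For the second assertion, shrink $(Y,Y')$ to a minimal pair with equal seminorms, by Zorn's lemma. If $\|g\|\neq0$, the loci $|g|=\|g\|$ in $Y$ and $Y'$ again have equal seminorms, namely $f\mapsto\lim\|fg^n\|/\|g\|^n$. By minimality $|g|=\|g\|$ on $Y$ and on $Y'$, for every $g$. Hence $Y=Y'$.
\end{proof}

\begin{df}
The \emph{residue field} $k(x)$ of $x\in V(C)$ is the perfect field of those $c\in k_C$ such that $ic=jc$ whenever $i,j:C\to C'$ satisfy $ix=jx$.
\end{df}

Let $N\subset C$ be a subfield containing $F$, with perfect residue field $k_N$. Any $c\in k_C\setminus k_N$ is separated by two embeddings which agree on $N$. Indeed, one uses Galois theory if $c$ is algebraic over $k_N$, and otherwise two copies of $C$ which are independent over the completed algebraic closure of $N$.

It follows that $k(x)$ does not change when $C$ is enlarged. Up to a canonical isomorphism it depends only on $\omega=\cl(x)$, and we also denote it by $k(\omega)$. For a morphism $f$ we have $k(f(x))\subset k(x)$, with equality if $f$ is injective.

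We recall one piece of linear algebra. Let $K_1,K_2$ be linearly disjoint over $k$, and let $c\in K_1K_2$. Choose a finite-dimensional $k$-subspace $E\subset K_2$ such that $\{(P,Q)\in(K_1\otimes E)^2:P=cQ\}$ is non-zero. The entries of the reduced echelon basis of this space generate the smallest field $K'$ between $k$ and $K_1$ such that $c\in K'K_2$. We call it the \emph{field of definition} of $c$.

\begin{prop}\label{indep}
Two points $x,y$ are independent if and only if $k(x)$ and $k(y)$ are linearly disjoint over $k$. In that case $k(x,y)=k(x)k(y)$.
\end{prop}

\begin{proof}
Suppose that $x,y$ are defined over independent fields $C_1,C_2$. Using orthonormal bases, we see that their residue fields $k_1,k_2$ are linearly disjoint and that $C_1C_2$ has residue field $k_1k_2$. So every $c\in k(x,y)$ lies in $k_1k_2$. If two embeddings $i,j$ of $C_1$ agree on $x$, then $i\otimes1$ and $j\otimes1$ agree on $(x,y)$, hence on $c$, hence on its field of definition. Thus $c\in k(x)k_2$. Symmetrically $c\in k_1k(y)$, and so $c\in k(x)k(y)$.

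Conversely, let $x,y$ be defined over $C$, with linearly disjoint residue fields. Let $(C_0,x_0)$ be a copy of $(C,x)$, and let $Y\subset M(C_0)_C$ be defined by $jx_0=x$. Let $\mathfrak a\subset k_C\otimes_kk_{C_0}$ be the ideal of the elements which vanish at all points of $Y$. By Lemma~\ref{sup} its formation commutes with extension of $C$, and $Y$ depends only on $x$. Hence, for finite-dimensional $E\subset k_{C_0}$, the reduced echelon basis of $\mathfrak a\cap(k_C\otimes E)$ has entries in $k(x)$.

The ideal $\mathfrak a$ contains no non-zero element $1\otimes e$. By linear disjointness it therefore meets the domain $k(y)\otimes k_{C_0}$ trivially. So the non-vanishing loci in $Y$ of the non-zero elements of this domain form a directed family of non-empty closed subspaces. At a point $j$ of their intersection, $x$ is defined over $j(C_0)$, whose residue field is linearly disjoint from $k(y)$.

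Now repeat the argument for $y$, with the point $j$ of $M(C_0)$ in the other role. We obtain fields of definition for $x$ and $y$ whose residue fields are linearly disjoint. Orthonormal families in one remain orthonormal over the other, so these fields are independent.
\end{proof}

\subsection{Generic points}

Let $G$ be a compact group. Multiplying independent points makes $B(G)$ a compact semigroup, with a separately continuous product $*$. The \emph{left stabilizer} of a class $\omega$ consists of the $x\in G(C)$ such that $x\omega_C=\omega_C$. The right stabilizer is defined similarly.

\begin{lem}\label{stab}
Let $z$ be of class $\omega$ and independent of $x$. Then $x$ lies in the left stabilizer of $\omega$ if and only if $xz$ is of class $\omega$ and independent of $x$. In particular stabilizers are closed subgroups.
\end{lem}

\begin{proof}
Take $x\in G(C)$ and $z$ independent of $C$. The field $k(xz)$ lies in $k(x)k(z)$, which is linearly disjoint from $k_C$ over $k(x)$. So if $k(xz)$ is linearly disjoint from $k(x)$, it is linearly disjoint from $k_C$. Apply Proposition~\ref{indep}. The resulting condition on $\cl(x)$ is closed by Lemma~\ref{limit}.
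\end{proof}

\begin{df}
The group $G$ is \emph{irreducible} if it is the left stabilizer of a class $\eta$. A point is \emph{generic} if it has class $\eta$, and \emph{generic over $C$} if it has class $\eta_C$. A closed subgroup $Q$ has \emph{bounded index} if the cardinality of $G(C)/Q(C)$ is bounded independently of $C$.
\end{df}

\begin{prop}\label{generic}
Let $G$ be a compact group.
\begin{enumerate}
\item If $\eta*\eta=\eta$, then $\eta$ is invariant under inversion, and its left and right stabilizers are equal and contain $\eta$.
\item An irreducible group has a unique generic class, and each of its points is a product of two generic points. It has no proper closed subgroup of bounded index.
\item There is a unique irreducible closed subgroup $G^0$ of bounded index. It is normal, it commutes with base extension, and $G/G^0$ is constant.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $z,z',z_1,z_2,\dots$ be independent of class $\eta$, and put $x_i=z_1\cdots z_i$. The pair $(x_i,x_n)$ has the class of $(z,zz')$ for $i<n$, and that of $(zz',z)$ for $i>n$. These classes are equal by Lemma~\ref{limit}. Applying $(a,b)\mapsto(a,a^{-1}b)$ gives
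\[ \cl(z,z')=\cl(zz',z'^{-1}). \]
So $\eta$ is invariant under inversion, and $zz'$ is independent of $z'$. By Lemma~\ref{stab} the right stabilizer contains $z'$. Inversion shows that it equals the left stabilizer.

(2) Two generic classes satisfy $\eta=\eta*\eta'=\eta'$. We have $x=(xz)z^{-1}$ with $z$ generic over a field of definition of $x$. Modulo a subgroup of bounded index, some two independent generic points $z,z'$ are congruent. The subgroup then contains the generic point $z^{-1}z'$, hence all points.

(3) A minimal closed left ideal of $B(G)$ contains an idempotent $\eta$, by the Ellis--Numakura lemma. Let $G^0$ be its stabilizer. By minimality, for every class $\omega$ there is $\omega'$ with $\omega'*\omega*\eta=\eta$. Let $x,x'\in G(C)$ have class $\omega$, and let $y$ be of class $\omega'$ and independent of $C$. Then $yx$ and $yx'$ lie in $G^0$, so $xG^0=x'G^0$. The index is thus bounded by the cardinality of $B(G)$, and $G/G^0$ is constant by Lemma~\ref{rational}. By (2), over every extension $G^0$ is the smallest closed subgroup of bounded index. This gives the other assertions.
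\end{proof}

We define $\dim G=\operatorname{trdeg}_kk(\eta)$, where $\eta$ is the generic class of $G^0$. By Proposition~\ref{indep} it is invariant under base extension, and an irreducible group with $k(\eta)=k$ is trivial.

Write $\gen Y$ for the smallest closed subgroup containing $Y$. Commutator subgroups and normal closures are always taken closed. The next lemma shows that these constructions commute with base extension, so that they obey the usual rules.

\begin{lem}\label{generate}
For every extension $C$, the group $\gen Y_C$ is generated by the classes $\omega_C$, for $\omega\in B(Y)$.
\end{lem}

\begin{proof}
Let $Q=\gen Y$, and let $Q_1\subset Q_C$ be generated by these classes. The points $x$ such that $\cl(x)_C$ lies in $Q_1$ form a closed subgroup containing $Y$, hence $Q$. Thus $Q_1$ contains $Q^0_C$, and it meets each coset of $Q^0_C$, since points of the same class lie in the same coset.
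\end{proof}

The following consequences of Proposition~\ref{generic} will be used without comment.
\begin{itemize}
\item Images of irreducible groups are irreducible. So are the subgroups generated by irreducible subgroups, and their normal closures.
\item If $Q_1,Q_2$ are irreducible and $Q_2$ normalizes $Q_1$, a product of independent generic points is generic in $Q_1Q_2$. If moreover $Q_1\cap Q_2=1$, then $\dim Q_1Q_2=\dim Q_1+\dim Q_2$.
\item Let $f$ be a morphism from the generic class of an irreducible group to a compact group, with $f(xy)=f(x)f(y)$ for independent generic $x,y$. Then $f$ extends to a homomorphism, whose graph is the stabilizer of the idempotent class $\cl(x,f(x))$.
\end{itemize}

\subsection{Reductions}

In this subsection and the next, $G$ is irreducible with generic class $\eta$.

\begin{df}
A \emph{reduction} of $G$ consists of a connected algebraic group $H$ over $k$ and of homomorphisms $\pi:G(C)\to H(k_C)$, compatible with embeddings, which take generic points to generic points.
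\end{df}

A reduction gives an inclusion $k(H)\subset k(\eta)$. Any compatible family of homomorphisms to an algebraic group is a reduction onto a closed connected subgroup, namely the Zariski closure of the image of a generic point. This applies to the restriction of a reduction to an irreducible subgroup, and to the product of two reductions.

\begin{prop}\label{weil}
The field $k(\eta)$ is the directed union of the fields $k(H)$, for all reductions $H$ of $G$.
\end{prop}

\begin{proof}
Let $f$ be a finite family in $k(\eta)$, stable under inversion. Let $x,x',y,y'$ be independent generic points. The fields of definition in $k(x)$ of the elements $f(yxy')\in k(x)k(y)k(y')$ generate a perfect field $L(x)$. Here $L\subset k(\eta)$ is the perfect closure of a finitely generated extension of $k$, and is stable under inversion.

Grouping $yxx'y'$ in two ways gives
\[ L(xx')\subset L(x)k(x')\cap k(x)L(x')=L(x)L(x'). \]
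By inversion, each of $L(x)$, $L(x')$, $L(xx')$ lies in the compositum of the other two, and any two are linearly disjoint. Writing $x=y^{-1}(yxy')y'^{-1}$ shows that $f(x)$ lies in $k(y)L(x)k(y')$, hence in $L(x)$.

We have obtained an associative birational group law on a perfect variety with function field $L$. By the Weil--Hrushovski theorem~\cite[Thms.~4.13, 5.23]{Poi}, such a law comes from a connected algebraic group $H$ with $k(H)=L$. This defines $\pi$ on generic points, multiplicatively on independent pairs.

For $x\in G(C)$, put $\pi(x)=\pi(xy)\pi(y)^{-1}$, with $y$ generic over $C$. Two choices which are independent over $C$ have the form $y$ and $yz$, with $z$ generic and independent of $(C,y)$, so they give the same value. Hence $\pi(x)$ is well defined and lies in $H(k_C)$. The formula shows that $\pi$ is a homomorphism.
\end{proof}

\begin{prop}\label{dom}
Let $\pi:G\to H$ be a reduction with $\dim G=\dim H$. A point $x$ is generic as soon as $\pi(x)$ is generic over $k$. In particular, a closed subgroup containing such a point is equal to $G$.
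\end{prop}

\begin{proof}
Let $x\in G(C)$, and let $y$ be generic over $C$. The points $\pi(xy)$ and $\pi(y)$ are algebraically independent, and $k(xy)$, $k(y)$ are algebraic over their coordinates. As $k$ is algebraically closed, these two fields are linearly disjoint. So $xy$ and $y$ are independent generic points, and $x=(xy)y^{-1}$ is generic.
\end{proof}

For a connected algebraic group $H$ over $k\subset\O_F$, let $H(\O)$ be the compact group with points $H(\O_C)$. Let $H(\O/\varpi)$ be its quotient by the congruence subgroup of level $\varpi$. Both are irreducible of dimension $\dim H$, the generic class of $H(\O)$ being the unique class with generic reduction.

A closed subspace of $H(\O)$ with trivial reduction lies in some congruence subgroup, because its space of classes is compact. Consequently, \emph{two morphisms from a compact space to $H(\O/\varpi)$ with the same reduction become equal after enlarging $\varpi$}.

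\begin{prop}\label{lift}
Every reduction $\pi:G\to H$ lifts to a surjective homomorphism $\psi:G\to H(\O/\varpi)$, for some $\varpi$.
\end{prop}

\begin{proof}
Let $z$ be generic and let $h\in H(\O_C)$ lift $\pi(z)$. Let $\Sigma\subset G\times H(\O)$ be the closed subspace given by the single class $\cl(z,h)$, and let $\Gamma=\Sigma\Sigma^{-1}$. Then $\Gamma$ surjects onto both factors and contains $(1,1)$. For each $(x,g)\in\Gamma$, the reduction of $g$ is $\pi(x)$.

The points $gg'g''^{-1}$, where $(x,g)$, $(x',g')$ and $(xx',g'')$ lie in $\Gamma$, form a closed subspace with trivial reduction. Modulo a congruence subgroup containing it, $\Gamma$ is the graph of a homomorphism.
\end{proof}

\subsection{The kernel of reduction}

A compact group is \emph{unipotent} if $x^{p^n}\to1$ for each of its points $x$. By Proposition~\ref{lift}, the reductions of an irreducible unipotent group are $p$-power torsion, so they are unipotent algebraic groups.

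\begin{lem}\label{sep}
If $B$ is a commutative unipotent compact group, then $\bigcap p^nB=0$.
\end{lem}

\begin{proof}
The intersection $D$ is $p$-divisible by compactness. So is $D^0$, because $pD^0$ has bounded index in $pD=D$. The reductions of $D^0$ are unipotent and $p$-divisible, hence trivial, and so $D$ is constant. The image of a character of $D$ is a finite $p$-divisible $p$-group. Hence $D=0$.
\end{proof}

\begin{prop}\label{inertia}
If $x\in G(C)$ is killed by all reductions of $G$, then $x^{p^n}\to1$.
\end{prop}

\begin{proof}
Take $C$ as base field. By Proposition~\ref{lift}, $x$ is killed by a lift of each of the given reductions, and so is $\gen x$. The cluster points of $x^{p^n}$ lie in the $p$-divisible commutative group $Q=\bigcap\gen x^{p^n}$. By Propositions~\ref{weil} and~\ref{indep}, right translation by $q\in Q(C')$ acts trivially on $k(\eta_{C'})=k_{C'}k(\eta)$.

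Suppose that $Q\neq1$. Replacing $Q$ by $Q^0$ if the latter is non-trivial, we may assume that $Q$ is irreducible or constant. Enlarging $F$, we may also assume that $Q(F)\neq1$. We shall construct a non-zero additive cocycle on $Q$ and then show that it vanishes.

\emph{Step (i): lattices.} Fix a generic $z\in G(C_0)$. For a generic $w\in G(C)$, let $Y_w\subset Y_{wQ}$ be the subspaces of $M(C_0)_C$ defined by $jz=w$ and by $jz\in wQ$. For $1\neq q\in Q(F)$, the spaces $Y_w$ and $Y_{wq}$ are disjoint. By Lemma~\ref{sup}, the seminorm of one of them differs from that of $Y_{wQ}$. All generic points have the same class, so the seminorms of $Y_w$ and $Y_{wQ}$ differ for every generic $w$.

Choose $e_1,\dots,e_n\in C_0$, with $n$ minimal, on whose $C$-span they differ. Identify this span with the linear forms on $C^n$, and put
\[ \Lambda(w)=\{v\in C^n:\ |\ell(v)|\leq\|\ell\|_{Y_w}\text{ for all }\ell\}. \]
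Define $\Lambda(wQ)$ in the same way. These are finitely generated $\O_C$-modules, whose formation commutes with extension of $C$. We have $\Lambda(w)\subsetneq\Lambda(wQ)$. By minimality of $n$ they have the same projection $\Lambda'$ to $C^{n-1}$. Hence $\Lambda(wQ)$ meets the last axis in a module $r\O_C\neq0$, and $\Lambda(w)$ meets it inside $r\m_C$. The number $|r|$ depends only on the class of $w$, so we may fix $r\in F$.

\emph{Step (ii): the cocycle.} Let $w,w'$ be generic points with $wQ=w'Q$. Lift $v\in\Lambda'$ to $\Lambda(w')$ and to $\Lambda(w)$, and subtract. This gives a well-defined element
\[ \delta(w,w')(v)\in r\O_C/r\m_C=k_C, \]
and $\delta(w,w'')=\delta(w,w')+\delta(w',w'')$.

The cocycle $\delta$ is not identically zero. Indeed, there is a linear form $\ell$ with $\ell(\Lambda(wQ))=\O_C$ and $\ell(\Lambda(w))\subset\m_C$. If $\delta=0$, then $\ell$ has absolute value $<1$ on every $\Lambda(w')$, over every extension. So $|\ell|<1$ at every point of $Y_{wQ}$, whereas $\|\ell\|_{Y_{wQ}}=1$.

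Filter $\Lambda'$ by the coordinate flag. Its graded pieces are modules $r_i\O_C$, where again $r_i\in F$ may be fixed independently of $w$. Take the first step of the filtration on which $\delta$ is not identically zero, and evaluate $\delta$ on the generator $r_i$ of the corresponding graded piece. We obtain a non-zero cocycle $d(w,w')\in k_C$ which is compatible with embeddings.

\emph{Step (iii): vanishing.} For $q\in Q(C)$ and $w$ generic over $C$, we can write $d(w,wq)=f_q(w)$ with $f_q\in k(\eta_C)$. Since $Q$ acts trivially on this field, the cocycle relation becomes $f_{qq'}=f_q+f_{q'}$. As $Q$ is $p$-divisible, all the $f_q$ vanish. Thus $d(w,wq)=0$ whenever $w$ and $q$ are independent.

If $Q$ is constant, this covers all pairs. If $Q$ is irreducible and $w'=wq$, choose $q_1\in Q$ generic over a field of definition of $w$ and $q$. Then
\[ d(w,w')=d(w,wqq_1)-d(w',w'q_1)=0. \]
In both cases $d=0$, a contradiction.
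\end{proof}

Propositions~\ref{generic}, \ref{weil} and~\ref{inertia} prove Theorem~\ref{A}.

\section{Almost simple groups}

From now on $p\geq5$. We use the standard structure theory of semisimple algebraic groups, and in particular that the non-zero structure constants of a Chevalley group are prime to $p$. The field $F$ will be enlarged finitely many times.

\subsection{The torus and the root subgroups}

\begin{lem}\label{start}
An almost simple compact group $G$ is irreducible. It has a reduction $\pi:G\to H$ with $H$ almost simple and $k(H)=k(\eta)$.
\end{lem}

\begin{proof}
The quotient $G/G^0$ has dimension zero, so it is trivial. By Proposition~\ref{weil}, $G$ has a non-trivial reduction $H_1$. Passing to a quotient, we may take $H_1$ either commutative or simple of adjoint type. By Proposition~\ref{lift}, some $H_1(\O/\varpi)$ is a quotient of $G$. So $H_1$ is simple and $\dim H_1=\dim G$. Every reduction above $H_1$ is a finite central cover of it. The kernels of such covers have bounded order, so there is a largest one.
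\end{proof}

In what follows we use only the conclusion of this lemma. It is preserved by base extension, and by passing to the quotient by a closed normal subgroup killed by $\pi$. By Proposition~\ref{inertia}, a closed subgroup of $G$ whose points have unipotent reduction is unipotent.

Fix a lift $\psi$ of $\pi$ and a maximal torus $T\subset H$, with root system $\Phi$ and root subgroups $H_\alpha$.

\begin{lem}\label{torus}
After enlarging $F$, there is a homomorphism $\tau:T(\O)\to G$ such that $\psi\tau$ is the natural projection.
\end{lem}

\begin{proof}
After enlarging $F$, we can choose $x\in G(F)$ such that $\psi(x)\in T(\O/\varpi)$ and $\pi(x)$ generates a Zariski dense subgroup of $T$. For each non-zero regular function $f$ on $T$, the condition $f(\pi(y))\neq0$ defines a non-empty closed subspace of $\gen x$. By compactness, $\gen x$ contains a point whose reduction is generic in $T$. So $\psi\gen x=T(\O/\varpi)$ by Proposition~\ref{dom}.

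Let $P$ be the fibre product of $T(\O)$ and $\gen x$ over $T(\O/\varpi)$. It is a commutative extension of the uniquely $p$-divisible group $T(\O)$ by a unipotent group. By compactness and Lemma~\ref{sep}, $\bigcap P^{p^n}$ maps isomorphically to $T(\O)$. It is the graph of $\tau$.
\end{proof}

Put $Z=\tau(T(\O))$. It is irreducible of dimension $\dim T$.

Let $\Delta$ be a finite cyclic group of order prime to $p$, acting on $G$ through a homomorphism to $T(\O)$. A \emph{weight} of a $\Delta$-stable compact group is a character $\Delta\to\overline{\mathbb F}_p^\times$ which occurs in some commutative subquotient killed by $p$. The isotypic parts of such a subquotient are cut out by idempotents of $\mathbb F_p[\Delta]$, so they are closed. We write characters additively, and note two properties.
\begin{itemize}
\item A non-trivial nilpotent unipotent group has a weight, by Lemma~\ref{sep} applied to its largest commutative quotient.
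\item Given a decreasing sequence of $\Delta$-stable closed normal subgroups with trivial intersection, every weight of the group is a weight of a graded piece. This follows from compactness, applied to the filtration induced on an isotypic subquotient.
\end{itemize}

\begin{df}
A \emph{root subgroup} for $\alpha\in\Phi$ is an irreducible closed subgroup $U\subset G$, normalized by $Z$, such that $\psi(U)=H_\alpha(\O/\varpi)$ and, for every $\Delta$, all the weights of $U/\gen{[U,U],U^p}$ have the form $p^i\alpha$.
\end{df}

Root subgroups exist. By compactness and Zorn's lemma, there is a minimal $Z$-stable closed subgroup $U$ with $\psi(U)=H_\alpha(\O/\varpi)$. Both $U^0$ and the preimage of the $\alpha$-isotypic part of $U/\gen{[U,U],U^p}$ have the same image under $\psi$ as $U$. They are therefore equal to $U$. We fix a root subgroup $U_\alpha$ for every $\alpha$.

\subsection{The big cell}

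A subset $\Psi\subset\Phi$ is \emph{convex} if it lies in a positive system and contains all the roots of the cone it spans. A root $\alpha\in\Psi$ is \emph{extremal} if some cocharacter vanishes on $\alpha$ and is positive on $\Psi\setminus\{\alpha\}$. Every convex set is obtained from a positive system by successively removing extremal roots. We write $U_\Psi=\gen{U_\alpha:\alpha\in\Psi}$, and $U^\pm=U_{\pm\Phi^+}$ for a positive system $\Phi^+$.

\begin{prop}\label{cell}
The following statements hold for every positive system.
\begin{enumerate}
\item The product map $U^-\times Z\times U^+\to G$ is injective. Its image contains every point whose reduction lies in the big cell of $H$.
\item If $\Psi$ is convex, then $\dim U_\Psi=|\Psi|$, and $U_\Psi=U_\alpha\ltimes U_{\Psi\setminus\{\alpha\}}$ for every extremal $\alpha$.
\item Each $U_\alpha$ is commutative, and $Z$ is transitive on its points with non-trivial reduction.
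\item If $\beta\neq\pm\alpha$, then $[U_\alpha,U_\beta]\subset\prod_{i,j\geq1}U_{i\alpha+j\beta}$.
\end{enumerate}
\end{prop}

\begin{proof}
In the first four steps we assume that $U^+$ is nilpotent, of class at most $c$, for every positive system. The last step removes this assumption.

\emph{Step (i): weights.} Let $\Psi'\subset\Psi$, with $\Psi$ convex, and let $Q$ be the normal closure in $U_\Psi$ of the $U_\beta$ for $\beta\in\Psi'$. Filter $Q$ by taking repeated commutators with $U_\Psi$, and let $B_s$ be the $s$-th graded piece. The group $B_s/pB_s$ is generated by the images of multiadditive equivariant maps on products $U_{\beta_1}\times\dots\times U_{\beta_s}$. Each $p^nB_s/p^{n+1}B_s$ is a quotient of it. By Lemma~\ref{sep}, every weight of $Q$ therefore has the form
\[ p^{i_1}\beta_1+\dots+p^{i_s}\beta_s,\qquad 1\leq s\leq c,\quad\beta_1\in\Psi',\quad\beta_j\in\Psi. \]

Let $\lambda$ be a cocharacter which is non-negative on $\Psi$ and positive on $\Psi'$. Let $\Delta=\mu_{p^f-1}$ act through $\lambda$. The weights of $Q$, seen in $\mathbb Z/(p^f-1)$, are then non-empty sums of powers of $p$, and the number of terms is bounded independently of $f$. A non-empty sum of fewer than $f$ powers of $p$ is not divisible by $p^f-1$. So for large $f$ these weights are non-zero, and no two weights of this kind add up to zero.

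For $\lambda$ regular and dominant, this gives $U^+\cap ZU^-=1$ and $Z\cap U^-=1$. If $\alpha$ is extremal and $\Psi'=\Psi\setminus\{\alpha\}$, we may take $\lambda$ vanishing on $\alpha$. The weights of $U_\alpha$ are then zero, so $U_\alpha\cap Q=1$.

\emph{Step (ii): dimensions.} The product map in (1) is injective by Step (i). A product $u^-zu^+$ of independent generic points has generic reduction, so it is generic by Proposition~\ref{dom}. Thus $U^-ZU^+$ contains all generic points. If $\pi(x)$ lies in the big cell, we make $x$ generic by multiplying it on the left by a point of $U^-Z$ and on the right by a point of $U^+$. This proves (1).

By injectivity, $\dim U^-+\dim Z+\dim U^+=\dim H$. Each term is at least the dimension of its image in $H$, so $\dim U^+=|\Phi^+|$.

Suppose now that $\dim U_\Psi=|\Psi|$, and let $\alpha$ be extremal. With $Q$ as in Step (i), we have $U_\Psi=U_\alpha\ltimes Q$. The same count gives $\dim U_\alpha=1$ and $\dim Q=|\Psi|-1$. The subgroup $U_{\Psi\setminus\{\alpha\}}$ of $Q$ has the same image in $H$ as $Q$, so it equals $Q$ by Proposition~\ref{dom}. This proves (2) by descending induction. In particular, multiplication $\prod_{\gamma\in\Psi}U_\gamma\to U_\Psi$ in a suitable order is a $Z$-equivariant isomorphism of spaces.

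\emph{Step (iii): commutativity.} Enlarging $F$, choose $u\in U_\alpha(F)$ with $\pi(u)\neq1$. Its $Z$-orbit is closed and contains a point with generic reduction, so it contains all generic points. Every point with non-trivial reduction has a generic conjugate under $Z$, so it also lies in the orbit.

Write $U_\alpha$ additively. For $x=z\cdot u$ in the orbit and any $y$, put $x\circ y=z\cdot y$. This is well defined, since the stabilizer of $u$ fixes the orbit, which generates $U_\alpha$. The operation $\circ$ is additive in $y$, and commutative on the orbit. The point $u+u$ lies in the orbit because $p\neq2$. For independent generic $x,y$ we obtain
\[ x+x+y+y=(u+u)\circ(x+y)=(x+y)\circ(u+u)=x+y+x+y. \]
So independent generic points commute, and $U_\alpha$ is commutative.

\emph{Step (iv): commutators.} All weights of $U_\gamma$ now have the form $p^i\gamma$. Hence a torsion point $t\in T(\O)$ acts trivially on $U_\gamma$ if $\gamma(t)=1$, and has no non-trivial fixed point there otherwise.

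Let $\Psi$ be the set of roots in the cone spanned by $\alpha$ and $\beta$. By (2), $[U_\alpha,U_\beta]$ lies in
\[ U_{\Psi\setminus\{\alpha\}}\cap U_{\Psi\setminus\{\beta\}}=U_{\Psi\setminus\{\alpha,\beta\}}. \]
A root $\gamma\in\Psi$ outside $\mathbb Z\alpha+\mathbb Z\beta$ has order $2$ or $3$ modulo this lattice. There is then a torsion point $t$ with $\alpha(t)=\beta(t)=1\neq\gamma(t)$. It fixes all the commutators, so their components in $U_\gamma$ are trivial. This proves (4). It follows that $U^+$ has class at most $|\Phi^+|$.

\emph{Step (v): nilpotence.} Let $N$ be the smallest closed normal subgroup of $G$ modulo which all the groups $U^+$ have class at most $|\Phi^+|$. It lies in $\ker\psi$. Suppose that $N\neq1$. It suffices to find a closed subgroup $N_1\subsetneq N$, normal in $G$, modulo which all the $U^+$ are nilpotent. Indeed, the images of the $U_\alpha$ are root subgroups of $G/N_1$, and the preceding steps applied to this quotient give $N\subset N_1$, a contradiction.

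If $N\neq N^0$, take $N_1=N^0$. The centralizer in $G$ of a point of the constant group $N/N^0$ has bounded index, so $N/N^0$ is central.

If $N$ is irreducible, so is $N\rtimes G$. By Proposition~\ref{weil}, this group has a reduction $P$ which is non-trivial on $N$. The groups $N$ and $U^+$ are unipotent, so the image $P^+$ of $N\rtimes U^+$ in $P$ is unipotent, hence nilpotent. Lift the reduction to $N\rtimes G\to P(\O/\varpi')$. After enlarging $\varpi'$, each $N\rtimes U^+$ maps into the nilpotent group $P^+(\O/\varpi')$. Let $N_1$ be the kernel of the lift on $N$. Then each $U^+$ acts nilpotently on $N/N_1$, and so it is nilpotent modulo $N_1$.
\end{proof}

\subsection{Rings of dimension one}

\begin{prop}\label{ring}
Let $R$ be a commutative compact ring whose additive group is irreducible of dimension one. Suppose that $R$ has a reduction $\chi$ to the additive group which is a ring homomorphism, and that all points outside the kernel of $\chi$ are units.

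Then there is a surjective ring homomorphism $\theta:\A\to R$ such that $\chi\theta$ is the usual residue map. Every unit has the form $\theta[t]$ with $t\in\O^\times$. After enlarging $F$, the map $\theta$ identifies $R$ with a ring $\O^\sharp/a$.
\end{prop}

\begin{proof}
Let $y$ be a non-unit. We first show that $\bigcap y^nR=0$, and for this we may assume that $y$ is rational. The relation $u\in yvR$ is closed, and it holds for $(u,v)=(y^n,y^m)$ when $n>m$. By separate continuity it holds for two independent points $u,v$ in a cluster class of $(y^n)$. By symmetry $v\in yuR$ as well. Hence $u\in y^2uR$, and $u=0$. Thus $y^n\to0$. If $r\in\bigcap y^nR$, the closed condition $r\in vR$ holds for all $v=y^n$, hence for $v=0$.

By Proposition~\ref{lift}, $\chi$ lifts to a surjection $R\to\O/\varpi$. After enlarging $\varpi$, it is a ring homomorphism. Its kernel $J$ consists of non-units and contains $p$. The closed subspaces $D_n=\{y^nr:y\in J,\ r\in R\}$ have intersection zero: by compactness, a point of the intersection lies in $\bigcap y^nR$ for a single $y\in J$.

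Let $P=\O\times_{\O/\varpi}R$. Let $\Gamma_n$ be the image of the ring homomorphism
\[ W(P)\longrightarrow\A\times R,\qquad x\longmapsto\bigl(\varphi^n(x_\O),\,w_n(x_R)\bigr), \]
where $w_n$ is the $n$-th ghost component. Each $\Gamma_n$ surjects onto $\A$, and the Witt vector Frobenius shows that $\Gamma_{n+1}\subset\Gamma_n$. So the subring $\Gamma=\bigcap\Gamma_n$ surjects onto $\A$.

Suppose that $(0,r)\in\Gamma$. For every $n$ we can write $r=\sum_{i\leq n}p^iy_i^{p^{n-i}}$ with $y_i\in J$. For fixed $m$ and every $n$, the point $r$ therefore lies in the sum of $p^mR$ and of $m$ copies of $D_n$. By compactness $r\in p^mR$ for all $m$, so $r=0$. Hence $\Gamma$ is the graph of a ring homomorphism $\theta$ with the required reduction.

By Proposition~\ref{dom}, the closed subspace $\theta[\O^\times]$ contains all generic points. So $\theta$ is surjective. Every unit is a quotient of two generic points, so it lies in $\theta[\O^\times]$.

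In particular, after enlarging $F$, we have $1+p=\theta[t]$ with $t\in1+\m_F$. The element $\xi=1+p-[t]$ has image $p$ in $W(k)$, so it defines an untilt, and $R$ is a quotient of $\O^\sharp$. On a closed ideal of $\O^\sharp$ the absolute value attains its maximum, so this ideal has the form $a\O^\sharp$.
\end{proof}

We shall use two complements.
\begin{itemize}
\item Two homomorphisms from $T(\O)$, or from $\O^\times$, to $R^\times$ which have the same reduction are equal. Indeed, for a non-unit $y$ and fixed $m$, the point $(1+y)^{p^n}-1$ lies in $p^mR+y^mR$ for large $n$. The quotient of the two homomorphisms thus has unipotent and $p$-divisible image, and Lemma~\ref{sep} applies. The same holds for homomorphisms to $Z$. We call this property \emph{rigidity}.
\item The points $[t]$, for $t$ generic, generate the additive group of $\A$. Indeed, the closed subgroup $S$ that they generate satisfies $S+p\A=\A$.
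\end{itemize}

\begin{cor}\label{module}
After enlarging $F$, each $U_\alpha$ is a free module of rank one over a ring $R_\alpha=\A/I_\alpha$ of the form $\O^\sharp/a$. The point $\tau(t)$ acts on it by $[\alpha(t)]$.
\end{cor}

\begin{proof}
Choose $u\in U_\alpha(F)$ with $\pi(u)\neq1$. By Proposition~\ref{cell}(3), every point of $U_\alpha$ has the form $(z_1-z_2)u$. So $U_\alpha$ is a cyclic module over the commutative group ring of $Z$, and is therefore a commutative ring with identity $u$. The multiplication is a morphism, since its graph is an image of $Z^4$.

The reduction to $H_\alpha$, with $\pi(u)$ taken as $1$, is a ring homomorphism, and the points outside its kernel are units. Apply Proposition~\ref{ring}. The last assertion follows from rigidity.
\end{proof}

\subsection{Comparison of the root subgroups}

A choice of basis gives an isomorphism $x_\alpha:R_\alpha\to U_\alpha$. Write $\theta_\alpha$ for the map $\A\to R_\alpha$.

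\begin{prop}\label{rankone}
We have $I_\alpha=I_{-\alpha}$. There is a homomorphism $h_\alpha:R_\alpha^\times\to Z$ with $h_\alpha(\theta_\alpha[t])=\tau(\alpha^\vee(t))$. The bases can be chosen so that
\begin{equation}\label{sl2}
x_\alpha(a)\,x_{-\alpha}(b)=x_{-\alpha}\Bigl(\frac b{1+ab}\Bigr)\,h_\alpha(1+ab)\,x_\alpha\Bigl(\frac a{1+ab}\Bigr)
\end{equation}
for all units $a,b$ such that $ab$ is generic.
\end{prop}

\begin{proof}
Write $x=x_\alpha$ and $y=x_{-\alpha}$. Suppose that $x(a)y(b)$ reduces to the big cell of a positive system containing $\alpha$. Then it lies in $U^-ZU^+$. It is fixed by the torsion points of $\ker\alpha$, so it lies in $U_{-\alpha}ZU_\alpha$.

\emph{Step (i): the unit groups.} The map $y$ embeds $R_{-\alpha}$ in $G/ZU_\alpha$. For $b$ a unit and $a$ generic over a field of definition of $b$, the point $x(a)$ takes $y(b)$ to some $y(b')$. The reduction of $b'$ is generic, so $b'$ is generic. The $U_\alpha$-orbit of $y(1)$ thus contains all the generic $y(b')$, and then all the $y(b)$ with $b$ a unit.

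This orbit is stable under $Z$. It is a torsor under $R_\alpha/P$, where $P$ is a $Z$-stable subgroup, hence an ideal. A point of $Z$ acting on $U_\alpha$ by $-1$ has a unique fixed point $o$ in the orbit, and $o$ is then fixed by $Z$. Define $j(b)\in R_\alpha/P$ by $y(b)=x(j(b))\,o$. The map $j$ is injective on the units, and
\[ j(\theta_{-\alpha}[t]^{-1}b)=\theta_\alpha[t]\,j(b). \]
For generic $a$, the unit $j(1)+a$ is a value of $j$. Hence $j(1)$ is a unit. It follows that $\theta_{-\alpha}[t]=1$ if and only if $\theta_\alpha[t]\equiv1\pmod P$.

Exchanging $\alpha$ and $-\alpha$, we conclude that $R_\alpha^\times$ and $R_{-\alpha}^\times$ are the same quotient $E$ of $\O^\times$, and that $P=0$. Rescale $x$ so that $j(b)=1/b$.

\emph{Step (ii): the three components.} Write $+$ and $+'$ for the additions of $R_\alpha$ and $R_{-\alpha}$. Let $a,b\in E$, with $ab$ generic. Step (i) determines the component of $x(a)y(b)$ in $U_{-\alpha}$. Its counterpart for $-\alpha$, applied to the inverse of this product, determines the component in $U_\alpha$. We obtain
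\[ x(a)y(b)=y(b/e)\,h\,x(a/e'),\qquad e=1+ab,\quad e'=1+'\kappa ab, \]
where $\kappa$ is a constant unit and $h\in Z$. Conjugating by $Z$ shows that $h$ depends only on $ab$. So $h=f(e)=f'(e')$, for two morphisms $f,f'$ defined on the generic class of $E$.

Let $a_1,a_2,b$ be independent and generic. Apply the formula twice to $x(a_1)x(a_2)y(b)$. The two values of $e$ which occur are $e_2=1+a_2b$ and $e_1=1+a_1b/e_2$. They are independent and generic, and $e_1e_2=1+(a_1+a_2)b$. Hence $f(e_1e_2)=f(e_1)f(e_2)$, and $f$ extends to a homomorphism $E\to Z$. The same holds for $f'$, by considering $x(a)y(b_1)y(b_2)$.

\emph{Step (iii): the additions.} The identity~\eqref{sl2} holds in $H$. It shows that $e$ and $e'$ have the same reduction, and that $f$ and $f'$ both reduce to $\alpha^\vee$. By rigidity, both are equal to a homomorphism $h_\alpha$ as in the statement. Letting $h$ act on $U_\alpha$ gives $e^2=e'^2$. Since $p\neq2$, we get $e=e'$.

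Thus $c+c'=c+'\kappa c'$ for independent generic $c,c'$. The left side is symmetric, which forces $\kappa=1$. The identity of $E$ is therefore generically additive, and it extends to an additive isomorphism $R_\alpha\to R_{-\alpha}$. This isomorphism takes $\theta_\alpha[t]$ to $\theta_{-\alpha}[t]$ for generic $t$. As these $[t]$ generate $\A$, we obtain $I_\alpha=I_{-\alpha}$.
\end{proof}

\begin{prop}\label{same}
The ideal $I_\alpha$ does not depend on $\alpha$.
\end{prop}

\begin{proof}
In rank one this has just been proved. Suppose that $\gamma=\alpha+\beta$ is a root. By Proposition~\ref{cell}, the commutator taken modulo the $U_{i\alpha+j\beta}$ with $i+j\geq3$ is a biadditive and $Z$-equivariant map $b:R_\alpha\times R_\beta\to R_\gamma$. The structure constants of $H$ are non-zero, so $b(1,1)$ is a unit.

The map $(\alpha,\beta):T(\O)\to\O^\times\times\O^\times$ is surjective. Equivariance therefore gives
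\[ b(\theta_\alpha(w),1)=\theta_\gamma(w)\,b(1,1) \]
for $w=[t]$ with $t\in\O^\times$, and then for all $w\in\A$ by additivity. Hence $I_\alpha\subset I_\gamma$. The relation $\alpha=\gamma+(-\beta)$ gives the opposite inclusion. In an irreducible root system of rank at least two, any two roots are joined by a chain of roots whose successive differences are roots.
\end{proof}

\subsection{The classification}

We use the following theorem of Abe~\cite{Abe}, due to Klingenberg~\cite{Kli} in type $A$. Let $S$ be a local ring of residue characteristic at least $5$, and let $\bH$ be a simply connected almost simple Chevalley group scheme. Then \emph{every non-central normal subgroup of $\bH(S)$ meets each root subgroup non-trivially}. Recall also that $\bH(S)$ is generated by its root subgroups, and that its positive unipotent subgroup is generated by the simple root subgroups.

\begin{proof}[Proof of Theorem~\ref{B}]
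Let $R=\O^\sharp/a$ be the common ring $R_\alpha$. Let $\bH$ be simply connected with root system $\Phi$, and put $G_1=\bH(R)$, with its standard subgroups $T_1$ and $U_1^\pm$. The homomorphisms $h_\alpha$, for $\alpha$ simple, define a homomorphism $T_1\to Z$. Through it, $T_1$ acts on each $U_\gamma$ by the character $\gamma$.

In $G_1\times G$, let $D$ be the graph of this homomorphism. For $\alpha$ simple, let $V_{\pm\alpha}$ be the group of the pairs $(x_{\pm\alpha}(r),x_{\pm\alpha}(r))$, with bases chosen as in Proposition~\ref{rankone}. Let $V^\pm$ be generated by the $V_{\pm\alpha}$, and let $\Gamma=\gen{V^-,D,V^+}$. The relation~\eqref{sl2} holds in $\Gamma$. For distinct simple roots $\alpha,\beta$, the groups $V_\alpha$ and $V_{-\beta}$ commute, by Proposition~\ref{cell}(4).

The group $V^\pm$ surjects onto $U_1^\pm$, and also onto $U^\pm$ by Proposition~\ref{dom}. Likewise, $\Gamma$ surjects onto $G_1$ and onto $G$. We shall prove that it is the graph of a homomorphism with central kernel.

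\emph{Step (i): the generic points of $\Gamma$ lie in $V^-DV^+$.} Let $\omega$ be the class of a product of independent generic points of $V^-$, $D$ and $V^+$. Its left stabilizer contains $V^-$ and $D$. By Lemma~\ref{stab}, it suffices to show that it contains each point $x\in V_\alpha(C)$ whose parameter is a unit, for $\alpha$ simple.

Let $Q$ be generated by the points $yuy^{-1}$, where $y\in V_{-\alpha}$ and $u\in V_{-\beta}$ are independent and generic, and $\beta\neq\alpha$ is simple. By Lemma~\ref{generate}, $Q_C$ is generated by those for which $(y,u)$ is generic over $C$. For such a pair, \eqref{sl2} gives $xy=y'hx'$, and so
\[ x(yuy^{-1})x^{-1}=y'(huh^{-1})y'^{-1}. \]
The pair $(y',huh^{-1})$ is again generic over $C$. Hence $x$ normalizes $Q$. So does $V_{-\alpha}$, because translation preserves the genericity of $y$. It follows that $Q$ is the normal closure in $V^-$ of the $V_{-\beta}$ with $\beta\neq\alpha$. In particular it is irreducible, and $V^-=QV_{-\alpha}$.

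A point of class $\omega_C$ can thus be written $qydv$, where $(q,y,d,v)$ is generic over $C$ in $Q\times V_{-\alpha}\times D\times V^+$. We have
\[ x\cdot qydv=(xqx^{-1})\cdot y'\cdot hd\cdot(d^{-1}x'd\,v). \]
The four factors on the right are again independent and generic over $C$. So $x$ stabilizes $\omega$, as required.

\emph{Step (ii): the group $A=\Gamma\cap(G_1\times1)$ is central.} It is normal in $G_1$. Suppose that it contains $s=(x_\alpha(r),1)$, with $\alpha$ simple. Let $g\in\Gamma$ be generic over a field of definition of $s$. Both $g$ and $gs$ lie in $V^-DV^+$. By uniqueness of the decomposition in the big cells of $G_1$ and $G$, we have $s\in V^+$.

The projection of $U_1^+\times U^+$ onto its two components of index $\alpha$ is a homomorphism, and it maps $V^+$ into $V_\alpha$. Hence $r=0$. By Abe's theorem, $A$ is central.

\emph{Step (iii): $\Gamma$ is a graph.} By Step (ii), $V^+$ is the graph of a surjective $T_1$-equivariant homomorphism $U^+\to U_1^+$. In both groups, the root subgroup of index $\gamma$ is the fixed locus of the torsion points of $\ker\gamma$. So this homomorphism induces a surjection between the root subgroups of each index. That surjection is additive and commutes with $R^\times$. It is therefore an $R$-linear surjection between free modules of rank one, hence bijective. Thus $V^+\to U_1^+$ is an isomorphism, and so is $V^-\to U_1^-$.

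Consequently $V^-DV^+\to G_1$ is injective. Let $s\in\Gamma$ have trivial image in $G_1$, and let $g$ be generic over a field of definition of $s$. Then $g$ and $gs$ lie in $V^-DV^+$ and have the same image, so $s=1$. Hence $\Gamma$ defines an isomorphism $G_1/A\simeq G$.

\emph{Step (iv): the converse.} The Shilov point of $\bH(\O^\sharp)$ is translation invariant, with residue field $k(\bH_k)$. So every quotient of this group is irreducible, of dimension at most $\dim\bH_k$. The group $G=\bH(\O^\sharp/a)/A$ reduces onto the adjoint group of $\bH_k$, whose groups of $k_C$-points are simple. A closed normal subgroup with non-trivial reduction therefore contains a point with generic reduction, and it equals $G$ by Proposition~\ref{dom}. Every non-trivial quotient of $G$ thus still reduces onto the adjoint group. It is non-commutative of dimension $\dim\bH_k$.

\emph{Step (v): uniqueness.} Consider a second presentation $G=\bH'(R')/A'$, with its quotient map $\theta':\A\to R'$. Its reduction factors through $\pi$ by an isogeny. Since $p\geq5$, this isogeny identifies the root systems.

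Let $Z'$ be the image of the standard torus of $\bH'(R')$. By Proposition~\ref{dom}, a generic point of $G$ is conjugate to a generic point $z$ of $Z$, and also to a generic point $z'$ of $Z'$. The reductions of $z$ and $z'$ generate dense subgroups of maximal tori. As in the proof of Lemma~\ref{torus}, we get $Z=\gen z$ and $Z'=\gen{z'}$ over a field of definition of these points. So we may assume that $Z'=Z$.

After enlarging $\varpi$, the standard root groups $U'_\alpha$ of the second presentation are root subgroups in our sense. So are the groups $\gen{U_\alpha,U'_\alpha}$, which therefore have dimension one by Proposition~\ref{cell}. Proposition~\ref{dom} gives $U_\alpha=U'_\alpha$.

Both $R$ and $R'$ are now the ring of endomorphisms of $U_\alpha$ generated by $Z$. The isogeny acts on root groups by a map $r\mapsto cr^{p^n}$, so $\theta'$ has the same reduction as $\theta_\alpha\varphi^m$ for some integer $m$. By rigidity these two maps agree on $[\O^\times]$, and hence on $\A$.
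\end{proof}

\begin{proof}[Proof of the Corollary]
If $a\neq0$, the ring $\O^\sharp/a$ has a non-zero principal ideal of square zero. The image in $G$ of the corresponding congruence subgroup is commutative and normal, and it has positive dimension. So $a=0$, and $A$ is finite. The untilt is unique up to Frobenius by Theorem~\ref{B}. The Frobenius orbits of untilts of characteristic zero are the closed points of the Fargues--Fontaine curve~\cite{FF}.
\end{proof}

\end{document}
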